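\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\MM}{M}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pp}{{\mathbb P}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sEnd}{{\mathcal E}nd\,}

\begin{document}

\title{Modular curves and generically smooth components of the Hilbert scheme of space curves}
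\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent For every $r\ge 1$ we construct a generically smooth component $V$ of the Hilbert scheme of smooth connected curves in $\pp^3$ and a dominant rational map from $V$ to the modular curve $X_1(r)$ whose general fibre is unirational. The Albanese variety of $V$ is therefore the Jacobian of $X_1(r)$. So generically smooth components can have arbitrarily large irregularity, and their rational points need not be dense over any number field.

The same holds for the moduli scheme of stable rank 2 bundles on $\pp^3$. In particular the rationality problem for its components has a negative answer, already for generically smooth components. The proofs rest on the deformation theory of very unstable bundles having a section which vanishes on a primitive multiple curve.
\end{abstract}

{\small\tableofcontents}

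\section{Introduction.}

The purpose of this paper is to show that unobstructed smooth space curves can move in irregular families. Let $\HH(d,g)$ be the Hilbert scheme of smooth connected curves of degree $d$ and genus $g$ in $\pp^3$, in characteristic zero. For every $r\ge1$ we find a generically smooth component $V$ of some $\HH(d,g)$ such that
$$\Alb(V)\simeq J_1(r),$$
where $J_1(r)$ is the Jacobian of the modular curve $X_1(r)$. In fact there is a dominant rational map $V\dashrightarrow X_1(r)$ with unirational general fibre (Theorem~\ref{main}). For $r\ge16$ it follows that the curves defined over a given number field are never dense in $V$ (Corollary~\ref{arith}).

Mumford \cite{Mu} found a non-reduced component of $\HH(14,24)$. Vakil \cite{Va} proved that all singularity types occur when the ambient dimension is allowed to vary, and asked what happens for curves in $\pp^3$. Our problem is a global counterpart of his question: what can a component look like when nothing goes wrong at its general point? Components of non-special curves dominate $\mathcal M_g$, so they need not be unirational by \cite{HM}. Chen and Hu \cite{CH} have recently used such components to study the odd homology of Chow varieties. We know, however, of no earlier generically smooth component in $\pp^3$ with non-zero Albanese variety. We do not decide Vakil's question itself.

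A closely related problem is whether the components of the moduli scheme of stable rank 2 bundles on $\pp^3$ are rational. We refer to \cite{H1}, \cite{H2} for the early questions on these schemes, and to \cite{KTT} for infinite series of rational components. Theorem~\ref{main} gives generically smooth components of this scheme with Albanese variety $J_1(r)$. For $r=11$ and $r\ge13$ they are not even rationally connected.

We start from a smooth curve $\Gamma$ and a primitive structure $Y$ of multiplicity $r+1$ on $\Gamma$, in the sense of B\u anic\u a and Forster \cite{BF}. The case $r=1$ is Ferrand's doubling \cite{Fe}. If the type $L$ of $Y$ is positive enough, then $Y$ is subcanonical exactly when $L^r$ is a twist of $\omega_\Gamma$. On a curve of genus one this produces $r$-torsion points. Section 3 contains what we need about $Y$ and its normal sheaf.

The Serre correspondence turns $Y$ into a very unstable bundle $F$, and the main point is to show that every first order deformation of $F$ keeps the destabilizing section. On $\pp^2$ the analogous statement is false, and Str\o mme's components of unstable bundles are non-reduced (\cite{St}, see also \cite{Dr}, sect.\ 1.2). In section 4 we show that the offending directions are excluded once a certain map to $H^1(\sO_\Gamma(-4))$ is onto, and we identify this map as $r$ times a surjective connecting homomorphism.

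In sections 5 and 6 we pass from $F$ to smooth curves and to stable bundles. These two steps follow known methods. The first is the comparison between a sheaf and the zero schemes of its sections (\cite{H1}, \cite{Kl}). The second uses monads with a symplectic middle term, as in \cite{Ei} and \cite{TTV}. We include the proofs. In section 7 we take $\Gamma$ to be a plane cubic.

\section{Notations and terminology.}

The ground field $k$ is algebraically closed of characteristic zero. Put $\pp=\pp^3$ and $\sO=\sO_{\pp}$. A subscheme $Y$ has ideal sheaf $\sI_Y$ and normal sheaf $\sN_Y$. Tensor products of line bundles are written multiplicatively. We let $\MM(0,c_2)$ be the moduli scheme of stable rank 2 bundles on $\pp$ with Chern classes $0,c_2$. A component of a scheme is \emph{generically smooth} if the scheme is smooth at its general point. For an irreducible variety $V$, we let $\Alb(V)$ be the Albanese variety of a smooth projective model. Its dimension is the irregularity $q(V)$.

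We recall the Serre correspondence (\cite{H1}, sect.\ 1). If $Y$ is a local complete intersection curve, then $\Ext^1(\sI_Y,\sO(c))\simeq H^0(\omega_Y(c+4))$. A nowhere vanishing section $\xi$ of $\omega_Y(c+4)$ defines an extension
\begin{equation}\label{serre}
0\to\sO(c)\to F^\vee\to\sI_Y\to0 .
\end{equation}
This is the Koszul complex of a section $s$ of a rank 2 bundle $F$ with $\det F\simeq\sO(-c)$. We have $F^\vee\simeq F(c)$ and $F|_Y\simeq\sN_Y$. Isomorphism classes of pairs $(F,s)$ correspond bijectively to pairs $(Y,[\xi])$, where $[\xi]$ is $\xi$ up to a scalar. We will use the exact sequences
\begin{gather}
0\to F(c)\xrightarrow{\ \iota\ }\sEnd F\to\sI_Y\otimes F\to0,\label{seqA}\\
0\to\sI_Y\otimes F\to F\to\sN_Y\to0.\label{seqB}
\end{gather}
The first is \eqref{serre} tensored with $F$. Its maps are $\iota(f)(w)=(s\wedge w)f$ and $u\mapsto u(s)$.

Components will be recognized by the following lemma.

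\begin{lemma}\label{count}
Let $f:A\to H$ be a morphism from an irreducible variety to a quasi-projective scheme. Suppose that for some $a\in A$,
$$\dim A-\dim f^{-1}(f(a))\ \ge\ \dim T_{f(a)}H .$$
Then the closure $V$ of $f(A)$ is a generically smooth component of $H$.

Suppose moreover that $p:A\to S$ is a dominant morphism of varieties which is constant on the fibres of $f$, and that the closure of $f(p^{-1}(z))$ is irreducible and unirational for every $z\in p(A)$. Then $p$ induces a dominant rational map $V\dashrightarrow S$ whose general fibre is irreducible and unirational.
\end{lemma}

\begin{proof}
By the theorem on fibre dimensions, $\dim V\ge\dim T_{f(a)}H$. So $H$ is smooth at $f(a)$, and $V$ is the component through this point.

The image of $(f,p):A\to V\times S$ is constructible and maps injectively to $V$. In characteristic zero its closure is therefore birational to $V$. Hence $p$ induces a morphism on a dense open subset $V'$ of $V$ contained in $f(A)$. Its fibre over $z$ is $V'\cap f(p^{-1}(z))$. This set is closed in $V'$, so it is open in the closure of $f(p^{-1}(z))$.
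\end{proof}

\section{The normal sheaf of a primitive multiple curve.}

In this section $\Gamma\subset\pp$ is a smooth connected curve of degree $d$ and genus $g$, and $\sJ=\sI_\Gamma$. We fix a line bundle $L$ on $\Gamma$ such that
\begin{equation}\label{pos}
\deg L>2g-2+4d,
\end{equation}
and put $M=(\det\sN_\Gamma)^{-1}L^{-1}$, so that $M^{-1}=\omega_\Gamma L(4)$. Note that $\deg L>0$. Since $\sN_\Gamma$ is a quotient of $\sO_\Gamma(1)^{\oplus4}$, the bundle $\sN_\Gamma\otimes L$ is globally generated, and
\begin{equation}\label{van}
H^1(L^i(v))=H^1(M^{-1}L^i(v))=H^1(\sN_\Gamma\otimes L(v))=0\quad\text{for } i\ge1,\ v\ge-4 .
\end{equation}

\begin{definition}
A subscheme $Y$ supported on $\Gamma$ is a primitive structure of multiplicity $m\ge2$ if, near each point of $\Gamma$, there are generators $x,y$ of $\sJ$ with $\sI_Y=(y,x^m)$. Its type is the line bundle $\sJ/(\sJ^2+\sI_Y)$.
\end{definition}

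If $Y$ has type $L$, then $\sJ^i\sO_Y/\sJ^{i+1}\sO_Y\simeq L^i$ for $0\le i<m$, and we have exact sequences of bundles on $\Gamma$
\begin{gather}
0\to M\to\sN_\Gamma^\vee\to L\to0,\label{conG}\\
0\to L^m\to\sI_Y/\sJ\sI_Y\to M\to0.\label{conY}
\end{gather}
Locally $M$, $L$ and $L^m$ are generated by $y$, $x$ and $x^m$. Part (i) of the next lemma is due to B\u anic\u a and Forster \cite{BF}.

\begin{lemma}\label{prim}
{\rm (i)} The primitive structures of type $L$ and multiplicity $2$ correspond to the points of a non-empty open subset of the projective space of lines in $H^0(\sN_\Gamma\otimes L)$. For $j\ge2$, those of multiplicity $j+1$ which contain a given one of multiplicity $j$ form an affine space under $H^0(M^{-1}L^j)$.

{\rm (ii)} Let $Y$ have type $L$ and multiplicity $m$. Then $\omega_Y(c+4)\simeq\sO_Y$ if and only if $L^{m-1}\simeq\omega_\Gamma(c+4)$.
\end{lemma}

\begin{proof}
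(i) A double structure is a surjection $\sN_\Gamma^\vee\to L$ up to a scalar. Such surjections exist, because a general section of a globally generated rank 2 bundle on a curve has no zeros.

Let $Y\subset Y'$ have multiplicities $j$ and $j+1$. Then $\sI_Y=\sI_{Y'}+\sJ^j$, and $\sI_Y\to\sI_Y/\sI_{Y'}\simeq L^j$ induces a retraction of $L^j\to\sI_Y/\sJ\sI_Y$. Conversely, a retraction is locally given by $y\mapsto ax^j$, and its kernel in $\sI_Y$ is $(y-ax^j,x^{j+1})$. Retractions exist by \eqref{van}, and they form an affine space under $\Hom(M,L^j)$.

(ii) By \eqref{conY} we have $\omega_Y|_\Gamma\simeq L^{-m}M^{-1}(-4)\simeq\omega_\Gamma L^{1-m}$. A trivialization of $\omega_Y(c+4)|_\Gamma$ lifts to $Y$, since $H^1(L^i)=0$ for $i\ge1$.
\end{proof}

From now on $Y$ has type $L$ and multiplicity $m=r+1$. We complete $x,y$ to local \'etale coordinates $x,y,z$ on $\pp$. Let $\sN'_Y$ be the image of the natural map $T_\pp\to\sN_Y$. The vector field $a\,\partial_x+b\,\partial_y+e\,\partial_z$ gives the homomorphism
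$$y\mapsto b,\qquad x^m\mapsto m\,a\,x^{m-1}.$$
This is zero exactly when $b\in\sI_Y$ and $a\in\sJ$. Hence $T_\pp\to\sN_\Gamma$ factors through $\sN'_Y$, and we get an exact sequence
\begin{equation}\label{defK}
0\to\sK\to\sN'_Y\to\sN_\Gamma\to0,
\end{equation}
where $\sK$ is locally generated by the image of $x\,\partial_y$. A section $\varphi$ of $\sK$ maps $\sI_Y$ into $\sJ\sO_Y$ and kills $x^m$, so it induces a map $\bar\varphi:M\to L$. This identifies $\sK/\sJ\sK$ with $M^{-1}L$. The $\sJ$-adic filtration of $\sK$ then has the quotients $M^{-1}L^i$, $1\le i\le r$.

\begin{proposition}\label{normal}
We have
$$h^0(\sN_Y)=h^0(\sN_\Gamma)+\sum_{i=1}^rh^0(M^{-1}L^i).$$
Moreover $H^0(\sK(v))\to H^0(M^{-1}L(v))$ is surjective for $v\ge-4$.
\end{proposition}

\begin{proof}
Locally $\sN_Y/\sN'_Y\simeq\sO_Y/(x^{m-1})$. By \eqref{conY} the restriction of this sheaf to $\Gamma$ is $L^{-m}$. So it is filtered by the negative line bundles $L^{i-m}$, $0\le i\le m-2$, and has no sections. Thus $H^0(\sN_Y)=H^0(\sN'_Y)$. Both statements now follow from \eqref{defK}, the filtration of $\sK$ and \eqref{van}.
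\end{proof}

\section{Deformations of the associated rank 2 bundle.}

In this section we keep the notations above and suppose in addition that
\begin{equation}\label{root}
L^r\simeq\omega_\Gamma(c+4).
\end{equation}
Comparing degrees with \eqref{pos}, we get $c>0$. By Lemma~\ref{prim} there is a nowhere vanishing section $\xi$ of $\omega_Y(c+4)$, hence a pair $(F,s)$. We say that $F$ is \emph{associated with} $(\Gamma,L)$.

Since $H^0(\sI_Y(-c))=0$, the sequence \eqref{serre} gives $H^0(F)=k\cdot s$. Therefore
\begin{equation}\label{recover}
\text{the isomorphism class of $F$ determines $Y$, $[\xi]$, $\Gamma$ and $L$.}
\end{equation}
Our aim is to compute $h^1(\sEnd F)$. Consider the composition
$$\delta_v:\ H^0(\sN_Y(v))\to H^1(\sI_Y\otimes F(v))\to H^2(F(c+v))$$
of the connecting homomorphisms of \eqref{seqB} and \eqref{seqA}.

\begin{proposition}\label{surj}
The map $\delta_v$ is surjective for $v\ge-4$.
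\end{proposition}

\begin{proof}
Since $\tr\iota(f)=s\wedge f$, there is a commutative diagram
$$\begin{array}{ccccccccc}
0&\to&F(c)&\to&\sEnd F&\to&\sI_Y\otimes F&\to&0\\
&&\ \downarrow{\scriptstyle s\wedge}&&\ \downarrow{\scriptstyle\tr}&&\ \downarrow{\scriptstyle\tau}\\
0&\to&\sI_Y&\to&\sO&\to&\sO_Y&\to&0
\end{array}$$
in which $\tau(u(s))=\tr u$ modulo $\sI_Y$. The map $H^2(F(c+v))\to H^2(\sI_Y(v))$ is injective by \eqref{serre}. Moreover
$$H^2(\sI_Y(v))\simeq H^1(\sO_Y(v))\simeq H^1(\sO_\Gamma(v)),$$
the last isomorphism by \eqref{van}. So it suffices to prove the surjectivity of
$$\delta'_v:\ H^0(\sN_Y(v))\to H^1(\sI_Y\otimes F(v))\xrightarrow{\ \tau\ }H^1(\sO_Y(v))\to H^1(\sO_\Gamma(v)).$$
From \eqref{conG} we get $0\to\sO_\Gamma\to\sN_\Gamma\otimes L\to M^{-1}L\to0$. Its connecting homomorphism
$$\partial:H^0(M^{-1}L(v))\to H^1(\sO_\Gamma(v))$$
is surjective by \eqref{van}. We \emph{claim} that
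\begin{equation}\label{claim}
\delta'_v(\varphi)=r\,\partial(\bar\varphi)\qquad\text{for }\varphi\in H^0(\sK(v)).
\end{equation}
Together with Proposition~\ref{normal}, this will finish the proof.

Cover $\pp$ by small affine open sets $U_\alpha$. If $U_\alpha$ meets $\Gamma$, choose coordinates as in section 3 and lift $\varphi$ to a section $D_\alpha=b_\alpha x_\alpha\,\partial_{y_\alpha}$ of $T_\pp(v)$. Otherwise put $D_\alpha=0$. Choose a frame of $F$ on $U_\alpha$, and let $\nabla^\alpha$ be the corresponding trivial connection. Then $\nabla^\alpha_{D_\alpha}s$ is a section of $F(v)$ which lifts $\varphi$. With $D_{\alpha\beta}=D_\alpha-D_\beta$, the image of $\varphi$ in $H^1(\sI_Y\otimes F(v))$ is represented by
\begin{equation}\label{cocycle}
\nabla^\alpha_{D_\alpha}s-\nabla^\beta_{D_\beta}s=\nabla^\alpha_{D_{\alpha\beta}}s+(\nabla^\alpha-\nabla^\beta)_{D_\beta}s .
\end{equation}
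The endomorphism $(\nabla^\alpha-\nabla^\beta)_{D_\beta}$ vanishes on $\Gamma$ because $D_\beta$ does. So the last term of \eqref{cocycle} contributes nothing to $\delta'_v(\varphi)$.

The field $D_{\alpha\beta}$ maps to zero in $\sN_Y(v)$, so it preserves $\sI_Y$. It also vanishes on $\Gamma$. Hence it acts $\sO_\Gamma$-linearly on $\sJ/\sJ^2$ and on $\sI_Y/\sJ\sI_Y$, where we suppress the twist by $v$. If $s=(f_1,f_2)$ in the frame on $U_\alpha$, then
$$\nabla^\alpha_{D_{\alpha\beta}}s=(D_{\alpha\beta}f_1,\ D_{\alpha\beta}f_2).$$
Since $f_1,f_2$ is a basis of $\sI_Y/\sJ\sI_Y$, the class $\delta'_v(\varphi)$ is represented by the trace of $D_{\alpha\beta}$ on this bundle.

The action on $\sJ/\sJ^2$ preserves $M$, which is the image of $\sI_Y$. Let $D_{\alpha\beta}$ act by $\mu_{\alpha\beta}$ on $M$ and by $\lambda_{\alpha\beta}$ on $L$. Each $D_\alpha$ acts nilpotently on $\sJ/\sJ^2$, so the difference $D_{\alpha\beta}$ has trace zero there. Thus $\lambda_{\alpha\beta}+\mu_{\alpha\beta}=0$. By the Leibniz rule, $D_{\alpha\beta}$ acts by $m\lambda_{\alpha\beta}$ on the subbundle $L^m$ in \eqref{conY}. Its trace on $\sI_Y/\sJ\sI_Y$ is therefore
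$$m\lambda_{\alpha\beta}+\mu_{\alpha\beta}=r\,\lambda_{\alpha\beta}.$$
Finally, the compositions $\sN^\vee_\Gamma\xrightarrow{D_\alpha}\sN^\vee_\Gamma(v)\to L(v)$ are local extensions of $\bar\varphi$. Their differences are $\lambda_{\alpha\beta}$ times the projection onto $L$. So $(\lambda_{\alpha\beta})$ represents $\partial(\bar\varphi)$, and \eqref{claim} follows.
\end{proof}

Put
\begin{equation}\label{ell}
\ell=\sum_{i=1}^r\bigl(h^0(M^{-1}L^i)+h^0(L^i)\bigr)-g .
\end{equation}
By \eqref{van} and Riemann-Roch, $\ell$ depends only on $d,g,r$ and $c$.

\begin{theorem}\label{tangent}
Let $(\Gamma,L)$ satisfy \eqref{pos} and \eqref{root}, and let $F$ be associated with $(\Gamma,L)$. Then the map $H^1(\sEnd F)\to H^1(F)$ induced by $u\mapsto u(s)$ is zero, and
$$h^1(\sEnd F)=h^0(\sN_\Gamma)+\ell .$$
\end{theorem}

\begin{proof}
Let $e:\sEnd F\to F$ be the map $u\mapsto u(s)$. Identify $F(c)$ with $F^\vee$ by $f\mapsto(\,\cdot\wedge f)$, and $\sEnd F$ with its dual by the trace. The transpose of $e$ is then given by $e^\vee(f)(w)=(w\wedge f)s$. The identity
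$$(s\wedge w)f+(w\wedge f)s+(f\wedge s)w=0$$
shows that $\iota$ is $e^\vee$ followed by the automorphism $u\mapsto\tr(u)-u$ of $\sEnd F$. Since $\delta_{-4}$ is surjective, $\iota$ induces the zero map
$$H^2(F(c-4))\to H^2((\sEnd F)(-4)).$$
Hence so does $e^\vee$, and $H^1(e)=0$ by Serre duality.

We have $H^0(\sI_Y\otimes F)=H^0(F)=k\cdot s$. So \eqref{seqB} identifies $H^0(\sN_Y)$ with the kernel of $H^1(\sI_Y\otimes F)\to H^1(F)$. We have just shown that this kernel contains the image of $H^1(\sEnd F)$. As $s$ is the image of the identity of $F$, the sequence \eqref{seqA} now yields an exact sequence
$$0\to H^1(F(c))\to H^1(\sEnd F)\to H^0(\sN_Y)\xrightarrow{\ \delta_0\ }H^2(F(c)).$$
By the proof of Proposition~\ref{surj}, $\delta_0$ has rank $h^1(\sO_\Gamma)=g$. Moreover
$$h^1(F(c))=h^1(\sI_Y)=h^0(\sO_Y)-1=\sum_{i=1}^rh^0(L^i).$$
We conclude by Proposition~\ref{normal}.
\end{proof}

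Now we let $(\Gamma,L)$ vary. Let $U$ be a smooth irreducible open subscheme of $\HH(d,g)$. Fix integers $r\ge1$ and $c$ such that $(2g-2+(c+4)d)/r$ is an integer greater than $2g-2+4d$. The pairs $(\Gamma,L)$ with $(\Gamma)\in U$ which satisfy \eqref{root} form a subscheme of the relative Picard scheme, finite and \'etale over $U$. We call any connected component $S$ of this subscheme a \emph{variety of roots}. It is smooth and irreducible of dimension $h^0(\sN_\Gamma)$.

For a fixed $(\Gamma,L)\in S$, Lemma~\ref{prim} shows that the pairs $(Y,[\xi])$ are parametrized by a rational variety $Q(\Gamma,L)$. It is an open subset of a projective bundle over a tower of affine bundles over an open subset of a projective space. Since $h^0(\sN_\Gamma\otimes L)-1=h^0(M^{-1}L)-g$, its dimension is
$$\bigl(h^0(\sN_\Gamma\otimes L)-1\bigr)+\sum_{j=2}^rh^0(M^{-1}L^j)+\bigl(h^0(\sO_Y)-1\bigr)=\ell .$$

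\begin{proposition}\label{family}
Let $S$ be a variety of roots. There are an irreducible variety $B$, a dominant morphism $p:B\to S$ and a vector bundle on $\pp\times B$, with fibres $F_b$, such that

{\rm (i)} $F_b$ is associated with $p(b)$, and $p^{-1}(\Gamma,L)$ is a finite union of open subsets of copies of $Q(\Gamma,L)$, each carrying the corresponding bundles,

{\rm (ii)} $\dim B=h^1(\sEnd F_b)$ for every $b$,

{\rm (iii)} for every $b$ there are only finitely many $b'$ with $F_{b'}\simeq F_b$, and they satisfy $p(b')=p(b)$.
\end{proposition}

\begin{proof}
Choose an \'etale morphism $S'\to S$, with $S'$ irreducible, over which the universal curve has a section. Then there is a universal line bundle $L$ over $S'$. By \eqref{van}, the spaces of sections in Lemma~\ref{prim} (i) form vector bundles compatible with base change, and so do the spaces $H^0(\omega_Y(c+4))$. We can therefore construct $Q(\Gamma,L)$ relatively over $S'$. At each step we may pass to a dense affine open subset of the base, and we may choose a representative $\xi$ of $[\xi]$.

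We obtain an irreducible affine variety $B$ of dimension $\dim S+\ell$, a flat family $\mathcal Y\subset\pp\times B$, and a nowhere vanishing element of
$$H^0(\omega_{\mathcal Y/B}(c+4))\simeq\Ext^1(\sI_{\mathcal Y},\sO_{\pp\times B}(c)).$$
The dual of the middle term of this extension is the required bundle. Then (i) holds by construction, (ii) follows from Theorem~\ref{tangent}, and (iii) from \eqref{recover}.
\end{proof}

\section{Components of the Hilbert scheme of smooth curves.}

In this section we replace the destabilizing section of $F$ by a general section of a high twist. Its zero scheme is smooth, but it still determines $(\Gamma,L)$.

\begin{theorem}\label{hilb}
Let $S$ be a variety of roots. For every $t\gg0$ there is a generically smooth component $V$ of the Hilbert scheme of smooth connected curves of degree $t^2-ct+(r+1)d$ in $\pp^3$, and a dominant rational map $V\dashrightarrow S$ whose general fibre is irreducible and unirational.
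\end{theorem}

\begin{proof}
Take $B$ as in Proposition~\ref{family}. By Serre's theorems and duality, for $t\gg0$ and all $b\in B$, the bundle $F_b(t)$ is globally generated and
$$H^i(F_b(t))=0\ \text{ for } i>0,\qquad H^i(F_b^\vee(-t))=0\ \text{ for } i<3 .$$
The pairs $(b,\sigma)$ with $\sigma\in H^0(F_b(t))$ form a vector bundle over $B$. Let $A$ be the open subset where the zero scheme $C$ of $\sigma$ is a smooth curve. By Bertini's theorem $A$ meets every fibre. Put $F=F_b$. The degree of $C$ is $c_2(F(t))=t^2-ct+(r+1)d$, and $C$ is connected because $H^1(\sI_C)\simeq H^1(F^\vee(-t))=0$. We get a morphism $f$ from $A$ to the Hilbert scheme.

The sequences \eqref{seqA} and \eqref{seqB} for the pair $(F(t),\sigma)$ are
\begin{gather*}
0\to F^\vee(-t)\to\sEnd F\to\sI_C\otimes F(t)\to0,\\
0\to\sI_C\otimes F(t)\to F(t)\to\sN_C\to0 .
\end{gather*}
Together with the vanishing above and Proposition~\ref{family} (ii), they give
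$$h^0(\sN_C)=h^0(F(t))-h^0(\sEnd F)+h^1(\sEnd F)=\dim A-h^0(\sEnd F).$$

Since $h^0(\sO_C)=1$, the Serre correspondence shows that $C$ determines $(F(t),\sigma)$ up to isomorphism. By Proposition~\ref{family} (iii), the fibre $f^{-1}(C)$ is therefore a finite union of orbits of automorphism groups isomorphic to ${\rm Aut}(F)$. So it has dimension at most $h^0(\sEnd F)$, and the map $A\to S$ is constant on it.

By Proposition~\ref{family} (i), the fibre of $A$ over $(\Gamma,L)$ is a finite union of open subsets of vector bundles over open subsets of $Q(\Gamma,L)$. These are rational varieties. Over a common dense open subset of $Q(\Gamma,L)$ they parametrize the same curves, so their images under $f$ have the same closure. Hence Lemma~\ref{count} applies.
\end{proof}

\begin{remark}\label{intrinsic}
A dense open subset of $V$ consists of curves $C$ as in the proof. For these the map to $S$ is intrinsic: $C$ determines $F$, which determines $(\Gamma,L)$. In particular the rational map $V\dashrightarrow S$ is $\PGL_4$-equivariant.
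\end{remark}

\section{Components of the moduli scheme of stable bundles.}

Now we come to the analogue of Theorem~\ref{hilb} for stable bundles.

\begin{theorem}\label{stable}
Let $S$ be a variety of roots with $c$ even. For infinitely many $c_2$ there is a generically smooth component $V$ of $\MM(0,c_2)$, and a dominant $\PGL_4$-equivariant rational map $V\dashrightarrow S$ whose general fibre is irreducible and unirational.
\end{theorem}

\begin{proof}
Take $B$ as in Proposition~\ref{family}. Choose $n$ such that $H^1(F_b(\frac c2\pm n))=0$ for all $b$, and put
$$W_b=F_b(\tfrac c2)\oplus\sO(n)\oplus\sO(-n).$$
This is a direct sum of two rank 2 bundles with trivial determinant, so it carries a symplectic form $\langle\ ,\ \rangle$. By the choice of $n$,
\begin{equation}\label{h1W}
h^1(S^2W_b)=h^1(\sEnd F_b)=\dim B .
\end{equation}
Choose $t_0$ such that all $W_b(t_0)$ are globally generated. Take $t\gg t_0$, so that $H^i(W_b(t))=0$ for $i>0$ and $H^i(W_b(-t))=0$ for $i<3$.

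Put $W=W_b$. As $W$ has rank 4, a general $\sigma\in H^0(W(t))$ has no zeros. It defines a self-dual monad
\begin{equation}\label{monad}
\sO(-t)\xrightarrow{\ \sigma\ }W\xrightarrow{\ \langle\sigma,\,\cdot\,\rangle\ }\sO(t).
\end{equation}
Its cohomology $G$ is a rank 2 bundle with $c_1=0$ and $c_2=t^2+c_2(W)$, and
$$H^0(G)=\{w\in H^0(W)\mid\langle\sigma,w\rangle=0\}.$$
Fix $w\ne0$. The image of the linear map $\sigma\mapsto\langle\sigma,w\rangle$ contains all degree $t$ multiples of some non-zero form of degree $t_0$. So its kernel has codimension at least $h^0(\sO(t-t_0))$, which exceeds $h^0(W)$ for $t\gg0$. Hence $H^0(G)=0$ for general $\sigma$, that is, $G$ is stable. Let $A$ be the variety of pairs $(b,\sigma)$ for which $\sigma$ has no zeros and $G$ is stable, and let $f:A\to\MM(0,c_2)$ be the induced morphism.

The tangent space of $\MM(0,c_2)$ at $(G)$ is $H^1(S^2G)$, and $H^0(S^2G)=0$ because $G$ is simple. The symmetric square of \eqref{monad} is a monad
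$$W(-t)\to S^2W\oplus\sO\to W(t)$$
with cohomology $S^2G$. Its hypercohomology gives an exact sequence
$$0\to H^0(S^2W)\oplus k\to H^0(W(t))\to H^1(S^2G)\to H^1(S^2W)\to0 .$$
With \eqref{h1W} we get
\begin{equation}\label{h1G}
h^1(S^2G)=\dim A-h^0(S^2W)-1 .
\end{equation}

It remains to bound the fibres of $f$. By \cite{OSS}, Ch.\ II, Lem.\ 4.1.3, morphisms between two monads $\sO(-t)\to W\to\sO(t)$ and $\sO(-t)\to W'\to\sO(t)$ correspond bijectively to morphisms between their cohomology bundles, provided $H^0$ and $H^1$ of $W^\vee(-t)$ and of $W'(-t)$ vanish. This holds for our monads.

So if $f(b',\sigma')=(G)$, then $W_{b'}\simeq W_b$, and $F_{b'}\simeq F_b$ by the Krull-Schmidt theorem. There are finitely many such $b'$, all with $p(b')=p(b)$. Suppose that also $f(b',\sigma'')=(G)$. Then the two monads are isomorphic, and the middle component $\phi$ of an isomorphism takes $\sigma'$ to a multiple of $\sigma''$. The symplectic form and its pullback by $\phi$ both define isomorphisms from the monad of $\sigma'$ to its dual. Since $\Hom(G,G^\vee)=k$, they are proportional.

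Thus $\sigma''$ lies in the orbit of $\sigma'$ under the group of automorphisms of $W_{b'}$ which preserve the form up to a scalar. This group has Lie algebra $H^0(S^2W_{b'})\oplus k$. Hence $\dim f^{-1}(G)\le h^0(S^2W)+1$. By \eqref{h1G} we can apply Lemma~\ref{count}. Its last hypothesis is checked as in Theorem~\ref{hilb}, and the equivariance follows as in Remark~\ref{intrinsic}.
\end{proof}

\section{Plane cubics and modular curves.}

In this section we apply the two preceding theorems to $U=\HH(3,1)$, the smooth irreducible 12-dimensional scheme of smooth plane cubics in $\pp^3$. Let $Y_1(r)$ be the coarse moduli curve of elliptic curves with a point of exact order $r$. It is irreducible, and $X_1(r)$ is its smooth compactification.

Let $S_r$ be the scheme of pairs $(\Gamma,\theta)$, where $(\Gamma)\in U$ and $\theta\in\Pic^0(\Gamma)$ has exact order $r$. It is finite and \'etale over $U$.

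\begin{lemma}\label{cubic}
The morphism $S_r\to Y_1(r)$ given by $(\Gamma,\theta)\mapsto(\Pic^0(\Gamma),\theta)$ is surjective, and its fibres are the $\PGL_4$-orbits. Moreover $S_r$ is irreducible.
\end{lemma}

\begin{proof}
The morphism is clearly surjective and constant on orbits. An isomorphism $(\Pic^0(\Gamma),\theta)\simeq(\Pic^0(\Gamma'),\theta')$ is induced by an isomorphism $\psi:\Gamma\to\Gamma'$. Translations act trivially on $\Pic^0$ and transitively on $\Pic^3$, so we may suppose that $\psi^*\sO_{\Gamma'}(1)\simeq\sO_\Gamma(1)$. Then $\psi$ extends to the planes of the two cubics, hence to $\pp^3$.

Each connected component of the smooth scheme $S_r$ is a union of orbits. It dominates $U$, hence the $j$-line, hence $Y_1(r)$. So two components have a common orbit, and they coincide.
\end{proof}

\begin{theorem}\label{main}
Let $r\ge1$. The Hilbert scheme of smooth connected curves in $\pp^3$ and the moduli scheme of stable rank $2$ bundles on $\pp^3$ with $c_1=0$ both have infinitely many generically smooth components $V$ with the following property. There is a dominant rational map $V\dashrightarrow X_1(r)$ whose general fibre is irreducible and unirational. In particular
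$$\Alb(V)\simeq J_1(r).$$
\end{theorem}

\begin{proof}
Choose $a\ge5$, even in the case of bundles, and put $c=ra-4$ and $L=\theta(a)$. Then $\deg L=3a>12$ and $L^r\simeq\sO_\Gamma(ra)\simeq\omega_\Gamma(c+4)$. So \eqref{pos} and \eqref{root} hold, and $S_r$ is a variety of roots by Lemma~\ref{cubic}.

Theorems~\ref{hilb} and~\ref{stable} give generically smooth components $V$ and equivariant rational maps $V\dashrightarrow S_r$. A general fibre of the composition $V\dashrightarrow X_1(r)$ is swept out by the $\PGL_4$-translates of a general fibre of $V\dashrightarrow S_r$. Hence it is irreducible and unirational. A rational map from $V$ to an abelian variety is constant on such fibres, so it factors through $X_1(r)$. This gives the last statement.
\end{proof}

If $r\ge5$ is prime, the genus formula for $X_1(r)$ gives
$$q(V)=\frac{(r-5)(r-7)}{24},$$
so the irregularity of generically smooth components is unbounded. In general $X_1(r)$ has positive genus for $r=11$ and $r\ge13$, and then $V$ is not rationally connected. The genus is at least two for $r=13$ and $r\ge16$.

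\begin{corollary}\label{arith}
Let $k=\overline{\mathbb Q}$, and let $V$ be one of the components of the Hilbert scheme constructed in Theorem~\ref{main}.

{\rm (i)} If $r=13$ or $r\ge16$, there is no number field $K$ such that the curves defined over $K$ are Zariski dense in $V$.

{\rm (ii)} If $r=11$ or $r\ge13$, a dense open subset of $V$ contains no curve defined over $\mathbb Q$.
\end{corollary}

\begin{proof}
Let $C$ belong to the open set of Remark~\ref{intrinsic} and be defined over $K$. Conjugating the construction by an element of ${\rm Gal}(\overline{\mathbb Q}/K)$ gives the same curve $C$. Since $C$ determines $(\Gamma,\theta)$, this pair is Galois invariant. So $\Gamma$ is defined over $K$, and $\theta$ is a $K$-rational point of order $r$ on its Jacobian.

In case (i), the set $X_1(r)(K)$ is finite by Faltings' theorem \cite{Fa}. Hence these curves $C$ lie in finitely many fibres of $V\dashrightarrow X_1(r)$. In case (ii), no elliptic curve over $\mathbb Q$ has a rational point of order $r$, by Mazur's theorem \cite{Ma}.
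\end{proof}

\begin{example}
For a plane cubic and $L=\theta(a)$, Theorem~\ref{tangent} gives
$$h^1(\sEnd F)=11+12r+3ar(r+2).$$
Take $r=11$ and $a=5$. Then $Y$ has degree $36$, the Chern classes of $F$ are $c_1=-51$ and $c_2=36$, and $h^1(\sEnd F)=2288$. For every $t\gg0$ we get a generically smooth component whose general curve is smooth of degree $t^2-51t+36$, with $\omega_C\simeq\sO_C(2t-55)$. Its Albanese variety is the elliptic curve $X_1(11)$.
\end{example}

\begin{remark}
The construction only produces covers defined by roots of line bundles. We do not know whether every curve over $\overline{\mathbb Q}$ can replace $X_1(r)$ in Theorem~\ref{main}.
\end{remark}

\end{document}
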